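\documentclass[12pt]{amsart}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue, urlcolor=blue]{hyperref}
\usepackage{amssymb}
\calclayout

\def\quot#1#2{#1/\!\!/#2}
\def\C{\mathbb C}
\def\O{\mathcal O}
\def\SL{\operatorname{SL}}
\def\GL{\operatorname{GL}}
\def\Sp{\operatorname{Sp}}
\def\SO{\operatorname{SO}}
\def\Hom{\operatorname{Hom}}
\def\End{\operatorname{End}}
\def\Aut{\operatorname{Aut}}
\def\Lie{\operatorname{Lie}}
\def\Spec{\operatorname{Spec}}
\def\rank{\operatorname{rank}}
\def\tr{\operatorname{tr}}
\def\inv{^{-1}}
\def\lieg{\mathfrak g}
\def\liek{\mathfrak k}
\def\pr{{\operatorname{pr}}}
\numberwithin{equation}{section}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{corollary}[subsection]{Corollary}

\title[Quotients of a given dimension]{Semisimple groups have finitely many quotients of each dimension}
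\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{13A50, 14L24, 14L30, 20G20}
\keywords{Invariants, semisimple groups, moment map, castling, Luna strata}

\begin{document}
\begin{abstract}
Let $G$ be a connected semisimple complex group and let $V$ be a $G$-module. Which varieties occur as the quotient $\quot VG$? Kempf showed that the only surface which occurs is $\C^2$. We show that in every dimension only finitely many varieties occur, with no restriction on $G$ or $V$. In particular, the numbers of generators and relations of the algebra of invariants are bounded in terms of its Krull dimension alone. We also show that only finitely many $2$-large modules have a quotient of a given dimension. The main idea is to embed the quotient in a Hamiltonian reduction, where castling can be applied to vectors and covectors together.
\end{abstract}

\maketitle

\section{Introduction}
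We work over $\C$. Let $G$ be a reductive group and $V$ a finite-dimensional $G$-module. We write $\O(V)$ for the polynomial functions on $V$, $Z=\quot VG$ for $\Spec\O(V)^G$ and $\pi\colon V\to Z$ for the quotient morphism. Each fiber of $\pi$ contains one closed orbit. The isotropy classes of these orbits divide $Z$ into its \emph{Luna strata\/} \cite{LunaSlice}. The isotropy groups belonging to the open stratum $Z_\pr$ are the \emph{principal isotropy groups\/}, and we put $V_\pr=\pi\inv(Z_\pr)$. The module is \emph{stable\/} if its general orbit is closed.

Kuttler and Reichstein \cite{KuttlerReichstein} and Schwarz \cite{SchVector} asked whether the variety $Z$ remembers its stratification. Behind this lies the question of how much of $(G,V)$ is recorded in $Z$, and of which varieties $Z$ occur at all. For finite groups and for tori there are already infinitely many surfaces $Z$. For connected semisimple groups, Kempf \cite{KempfSurfaces} proved that $Z\simeq\C^2$ whenever $\dim Z=2$. In dimension three there are singular quotients, such as that of the binary quintics. Our main result is the following.

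\begin{theorem}\label{thm:main}
Let $d\geq0$. Up to isomorphism there are only finitely many $d$-dimensional varieties of the form $\quot VG$, where $G$ is any connected semisimple group and $V$ is any $G$-module.
\end{theorem}

Neither the rank of $G$ nor the dimension of $V$ is bounded in the theorem. For example, $n$ copies of $\C^n$ give the quotient $\C$ for every $\SL_n$. The theorem does not follow from the usual properties of the singularities of $Z$. The threefolds $xy=z^a-w^b$, with $a$, $b\geq2$ coprime, are factorial cones with rational Gorenstein singularities and simply connected smooth locus, yet only finitely many of them can be such quotients.

\begin{corollary}\label{cor:bounds}
For $G$ connected semisimple, the minimal number of generators of $\O(V)^G$, the minimal number of relations and the homological dimension are bounded by a function of $\dim\quot VG$. So is the number of Luna strata, provided that every derivation of $\O(V)^G$ lifts to an invariant vector field on $V$.
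\end{corollary}

Following \cite{SchLiftingDOs}, call $V$ \emph{$2$-large\/} if its principal isotropy groups are finite, $V\setminus V_\pr$ has codimension at least $2$, and the set $\{v\mid\dim G_v=m\}$ has codimension at least $m+2$ for every $m\geq1$. Derivations lift for such modules. For a fixed semisimple group, almost all modules whose irreducible summands are faithful for $\lieg$ are $2$-large; see \cite[Theorems 1.3 and 1.4]{SchVector}. For $2$-large modules we have finiteness of the module itself, uniformly in the group.

\begin{theorem}\label{thm:large}
Let $d\geq0$. Up to isomorphism there are only finitely many pairs $(G,V)$ where $G\subset\GL(V)$ is connected semisimple, $V$ is $2$-large and $\dim\quot VG=d$.
\end{theorem}

We should compare these results with earlier finiteness theorems. Popov \cite{PopovFinite,PopovSyzygies} fixes the group and shows that, up to trivial summands, only finitely many modules have invariants of a given homological dimension. Sato and Kimura \cite{SatoKimura} use castling to classify the irreducible prehomogeneous modules. Bocklandt, Le Bruyn and Van de Weyer \cite{BLV} show that the affine quotients of quivers by general linear groups have finitely many singularity types in each dimension, and Domokos \cite{Domokos} proves finiteness for quiver moduli whose dimension vector lies in the fundamental set. We know of no earlier case of Theorem \ref{thm:main} with $d\geq3$. Our proof gives neither a list of the quotients nor an explicit bound.

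The main difficulty for reducible modules is that castling does not apply to a factor $\SL(F)$ which acts through both $F$ and $F^*$. For quivers, this is the restriction of reflections to sinks and sources (compare \cite{Domokos}). We get around it by viewing $Z$ as a fixed component of a $\C^*$-action on the Hamiltonian reduction of $V\oplus V^*$. There we use a version for special linear groups of the reflection functors of \cite{CBH,Lusztig}.

In \S\ref{sec:minimal} we show that $Z$ is the quotient of a module with at most $\dim Z$ irreducible summands. In \S\ref{sec:castling} we carry out the castling. In \S\ref{sec:large} and \S\ref{sec:affine} we bound the dimension of the resulting module and deduce the results above.

\section{Minimal presentations}\label{sec:minimal}
We would like to shrink $V$ as in the theorem of Luna and Richardson \cite{LunaRichardson}, but we must keep the group connected. The following condition makes this possible. A \emph{presentation\/} of $Z$ is a module $V$ of a connected reductive group $G$, with an identification $\quot VG=Z$, such that
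\begin{itemize}
\item[$(*)$] for every prime element $h\in\O(Z)$, the set $\{v\in V\mid h(v)=0,\ dh_v\neq0\}$ has dense image in the divisor $\{h=0\}$ of $Z$.
\end{itemize}
We call $Z$ \emph{admissible\/} if it is factorial, has a presentation, and has no nontrivial finite cover by an irreducible normal variety which is \'etale in codimension one. The next lemma is well known (see \cite{Panyushev}).

\begin{lemma}\label{lem:admissible}
If $G$ is connected semisimple, then $Z=\quot VG$ is admissible.
\end{lemma}

\begin{proof}
The irreducible factors of an invariant are invariant. Hence $\O(Z)$ is factorial and its primes remain prime in $\O(V)$, which gives $(*)$. Every $G$-stable divisor in $V$ is defined by an invariant, so inverse images of sets of codimension at least two have codimension at least two. Let $Z'\to Z$ be a cover as above. The complement of a closed subset of $V$ of codimension at least two is simply connected, so $\pi$ lifts to $Z'$ on such a complement. The lift is $G$-invariant and extends to $V$. It induces a section of $Z'\to Z$, so $Z'=Z$.
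\end{proof}

Let $\lambda$ be a one-parameter subgroup of $G$. Let $V_0$ be its fixed space and $V_+$ the space of $v$ such that $\lim_{t\to0}\lambda(t)v$ exists. Let $P$ be the corresponding parabolic subgroup and $L$ the centralizer of $\lambda$, which is connected. We have a proper morphism
$$
q\colon G\times^PV_+=\{(gP,v)\mid g\inv v\in V_+\}\to V.
$$

\begin{lemma}\label{lem:levi}
Let $(G,V)$ be a presentation of $Z$. Suppose that there is a closed subset $C\subset G\times^PV_+$ such that the general fiber of $C\to V$ is a flag variety (possibly a point). Then $(L,V_0)$ is a presentation of $Z$.
\end{lemma}

\begin{proof}
The variety $V'=\Spec\O(G\times^PV_+)$ is irreducible and finite over $V$. Each general fiber of $C$ maps to a single point of $V'$. So the image of $C$ has dimension $\dim V$, hence is all of $V'$, and $V'\to V$ is birational. Thus $V'=V$ and $\O(V)^G=\O(V_+)^P=\O(V_0)^L$.

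Let $h\in\O(Z)$ be prime and let $v$ be a point with $h(v)=0$ and $dh_v\neq0$. Take a general line $\ell$ through $v$. A proper family over a smooth curve with rationally connected general fiber has a section \cite{GHS}. So $C$ has a section over $\ell$, and $h\circ q$ has nonzero differential at a point above $v$. Now $h\circ q$ sends $(gP,v)$ to $h(\lim_{t\to0}\lambda(t)g\inv v)$. Hence $h|_{V_0}$ has nonzero differential at a point above $\pi(v)$. This proves $(*)$ for $V_0$.
\end{proof}

\begin{lemma}\label{lem:minimal}
Let $(G,V)$ be a presentation of $Z$ with $G\subset\GL(V)$ and $\dim V$ as small as possible. Let $H$ be a principal isotropy group. Then $V$ is stable, $H^0$ is a torus, and $N_G(H)$ centralizes no nontrivial one-parameter subgroup of $H^0$.
\end{lemma}

\begin{proof}
The closure $\Sigma$ of $GV^H$ contains all closed orbits. If $V$ is not stable, then the generic point $\eta\in V(\C(V))$ is not in $\Sigma$. By Kempf's rationality theorem \cite[Theorem 4.2]{KempfInstability}, there is a one-parameter subgroup defined over $\C(V)$ along which $\eta$ has a limit in $\Sigma$. It is conjugate under $G(\C(V))$ to some $\lambda$ defined over $\C$. So $q$ has a rational section and $V_0\neq V$. By Lemma \ref{lem:levi} this contradicts minimality.

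Thus $V$ is stable. Suppose that $\lambda$ is a nontrivial one-parameter subgroup of $H^0$ whose $H^0$-conjugacy class is preserved by $N_G(H)$. Then $N_G(H)\subset H^0L$. Let $C$ be the closure of $\{(gP,gv)\mid g\in G,\ G_v=H\}$. Its general fiber is a translate of $N_G(H)P/P=H^0/(H^0\cap P)$, which is a flag variety. Again we contradict minimality. The conjugacy class of the sum of the positive coroots of $H^0$ is preserved by all automorphisms. So $H^0$ is a torus, and the last assertion follows too.
\end{proof}

Given a decomposition $V=U_1\oplus\dots\oplus U_e$ into irreducible modules, we let $T=(\C^*)^e$ be the torus which acts by a scalar on each summand.

\begin{proposition}\label{prop:minimal}
Let $Z$ be admissible. Then $Z=\quot VG$ where $G$ is connected semisimple, $V$ is stable, the identity component of a principal isotropy group is a torus, and $T$ acts on $Z$ with finite kernel. In particular, $e\leq\dim Z$.
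\end{proposition}

\begin{proof}
Take $(G,V)$ as in Lemma \ref{lem:minimal}. We first show that $G$ and $[G,G]$ have the same invariants. If not, there is an irreducible homogeneous semi-invariant $f$ with nontrivial character. For each prime divisor $D\subset Z$, use $(*)$ to choose a prime divisor $\widetilde D\subset V$ which dominates $D$ and along which the equation of $D$ has a simple zero.

We may assume that $\{f=0\}$ is none of the $\widetilde D$. For if $\{f=0\}=\widetilde D$, then the equation of $D$ is homogeneous and has another irreducible factor with nontrivial character, and we replace $f$ by this factor. Since $V$ is stable, every element of $\O(V_f)^G$ is a rational function on $Z$. It has no pole along any $\widetilde D$, so it is regular. Thus $\quot{V_f}G=Z$.

The group $G\times\C^*$ has only constant invariants on $V_f$. By Luna's theorem \cite[III.1]{LunaSlice}, $V_f$ is a homogeneous vector bundle over its closed orbit. That orbit is the closed $G$-orbit in $V_f$ above $\pi(0)$, since the latter is unique and hence $\C^*$-stable. It is not a point because $0\notin V_f$. So $V_f\simeq G\times^RW$ for a reductive subgroup $R$ and an $R$-module $W$ with $\dim W<\dim V$. Then $Z=\quot WR$, and $W$ satisfies $(*)$. By $(*)$, the Galois cover $\quot W{R^0}\to Z$ is unramified at some divisor, hence at every divisor, above each $D$. So it is an isomorphism, and $(R^0,W)$ is a smaller presentation. This is a contradiction.

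We may therefore take $G$ semisimple. Let $T_0$ be the identity component of the kernel of $T$ on $Z$ and put $\widetilde G=GT_0$. Lemma \ref{lem:minimal} applies to $(\widetilde G,V)$ as well. Since $T_0$ preserves the closed $G$-orbits, a principal isotropy group $\widetilde H$ maps onto the torus $\widetilde G/G$, which has dimension $\dim T_0$. If $T_0\neq1$, take a one-parameter subgroup of the torus $\widetilde H^0$ with nontrivial image in $\widetilde G/G$. The sum of its finitely many conjugates under $N_{\widetilde G}(\widetilde H)$ is nontrivial and centralized by $N_{\widetilde G}(\widetilde H)$. This contradicts Lemma \ref{lem:minimal}.
\end{proof}

\section{Castling in the moment fiber}\label{sec:castling}
From now on $G$ is simply connected semisimple and acts on $V=U_1\oplus\dots\oplus U_e$ with finite kernel. Let $E=V\oplus V^*$, with moment map $\mu(v,u)(\xi)=\langle u,\xi v\rangle$. Let $M=\quot{\mu\inv(0)}G$, with its reduced structure. Let $T^+\subset\GL(E)$ be generated by $T$ and the scalars on $V^*$. This torus acts on $M$ and multiplies the symplectic form by a character $\omega$. We may \emph{flip\/} any summand, that is, replace $U_j$ by $U_j^*$, without changing $E$, $\mu$, $T$, $T^+$ or $\omega$.

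Fix an admissible variety $Z$ of dimension $d$ and a module as in Proposition \ref{prop:minimal}. Let $T_Z\subset\Aut(Z)$ be the image of its torus $T$. A \emph{model\/} of $Z$ consists of a pair $(G,V)$, a one-parameter subgroup $\sigma$ of $T^+$ with $\omega\circ\sigma\neq1$, and an identification of $Z$ with an irreducible component of $M^\sigma$, such that the following hold.
\begin{enumerate}
\item[(M1)] The action of $T$ on $Z$ has finite kernel and image $T_Z$.
\item[(M2)] If $Gx\subset\mu\inv(0)$ is the closed orbit above a general point of $Z$, then $G_x^0$ is a torus and $\dim V-\dim Gx=d$.
\end{enumerate}
The module of Proposition \ref{prop:minimal} gives a model, with $\sigma$ the scalars on $V^*$, since then $M^\sigma=\quot VG$.

We say that $Z$ \emph{splits\/} if some one-parameter subgroup of $T_Z$ defines a nonnegative grading of $\O(Z)$ for which $\dim\O(Z)_0=d-1$.

\begin{lemma}\label{lem:split}
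If $Z$ splits, then $Z\simeq Z_0\times\C$ with $Z_0$ admissible.
\end{lemma}

\begin{proof}
The ideal $\O(Z)_{>0}$ is prime of height one, so it has a homogeneous generator $f$, and $\O(Z)$ is the polynomial ring $\O(Z)_0[f]$. Factoriality and the condition on covers pass to $Z_0=\Spec\O(Z)_0$. A power of the one-parameter subgroup lifts to the torus $T$ of the module $(G,V)$ of Proposition \ref{prop:minimal}, and $(G\times\C^*,V)$ is a presentation of $Z_0$.
\end{proof}

Suppose that a simple factor $\SL(F)$ of $G$ acts on $V$ as a sum of trivial modules and $k$ modules isomorphic to $F$ or $F^*$. We call $V$ \emph{reduced\/} if $k\geq2\dim F$ for every such factor.

\begin{proposition}\label{prop:castling}
If $Z$ does not split, then it has a model in which $V$ is reduced.
\end{proposition}

\begin{proof}
Take a model with $\dim V$ minimal. Suppose that $G=\SL(F)\times G''$, where $\SL(F)$ is as above and $k<2n$, $n=\dim F$. After flipping, $V=\Hom(W,F)\oplus V''$, where $W$ and $V''$ are $G''$-modules and $\dim W=k$. Write points of $E$ as $(A,B,x'')$ with $A\colon W\to F$ and $B\colon F\to W$. Giving $A$ degree $1$ and $B$ degree $-1$ defines a one-parameter subgroup of $T$ and a grading of $\O(M)$. Let $M^+$ be the open set where some homogeneous function of positive degree is nonzero. By (M1), the grading of $\O(Z)$ is nontrivial. Interchanging $F$ and $F^*$ and flipping if necessary, we may assume that $Z$ meets $M^+$.

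The invariants of $\SL(F)$ on $E$ are generated by the coordinates of $\wedge^nA$, $\wedge^nB$, $BA$ and $x''$. So $A$ is surjective above $M^+$, and $k\geq n$. The invariant $\tr AB$ has nonzero weight for $\sigma$, and $AB$ is a scalar on $\mu\inv(0)$. So $AB=0$ above $M^\sigma$. If $k=n$, then $\det B$ vanishes on $Z$ and $\O(Z)=\O(Z)_0[\det A]$, so that $Z$ splits. Hence $n'=k-n$ satisfies $0<n'<n$.

Let $F'=\C^{n'}$, $G'=\SL(F')\times G''$ and $V'=\Hom(F',W)\oplus V''$. We use primes for the associated objects, and write points of $E'$ as $(A',B',x'')$. We show that $(G',V')$ gives a model, which contradicts minimality.

Identify $\wedge^nW^*$ with $\wedge^{n'}W$ by a volume form. Let $Y$ be the variety of triples $(p,\varphi,x'')$ where $p\in\wedge^{n'}W$ is nonzero and decomposable, with associated $n'$-plane $W_p$, and $\varphi\in\End(W)$ satisfies
$$
\varphi(W)\subset W_p\subset\ker\varphi,\qquad \tr(\varphi\,\xi|_W)+\mu''(x'')(\xi)=0\quad(\xi\in\lieg'').
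$$
Here $\mu''$ is the moment map of $V''$. The maps
\begin{align*}
\{\mu=0,\ A\text{ surjective},\ AB=0\}&\to Y,& (A,B,x'')&\mapsto(\wedge^nA,-BA,x''),\\
\{\mu'=0,\ A'\text{ injective},\ B'A'=0\}&\to Y,& (A',B',x'')&\mapsto(\wedge^{n'}A',A'B',x'')
\end{align*}
are $G''$-equivariant principal bundles for $\SL(F)$ and $\SL(F')$.

Let $t\in T^+$ act by $A\mapsto At_W\inv$ and $B\mapsto\omega(t)t_WB$. Choose $c$ with $c^{n'}=(\det t_W)\inv$. Then
$$
A'\mapsto c\,t_WA',\qquad B'\mapsto\omega(t)c\inv B't_W\inv,
$$
together with the given action on $x''$, induces the same automorphism of $Y$. Since $k\neq n'$, this defines an isogeny from a finite cover of $T^+$ to $T'^+$ which preserves $\omega$. Let $\sigma'$ correspond to a power of $\sigma$.

Let $X\subset E$ and $X'\subset E'$ be the closures of the two total spaces. On $X$ we have $\rank B\leq n'<n$, so $\O(X)^{\SL(F)}$ is generated by the coordinates of $p$, $\varphi$ and $x''$. The algebra $\O(X')^{\SL(F')}$ is generated by these and the coordinates of $q=\wedge^{n'}B'$, and $p\otimes q=\wedge^{n'}\varphi$. Grade both by the degree in $p$ minus the degree in $q$. For the closed subsets $Q=\quot XG\subset M$ and $Q'=\quot{X'}{G'}\subset M'$ we obtain
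$$
\O(Q)=\O(Q')_{\geq0}.
$$
Inverting elements of positive degree, we get $Q\cap M^+\simeq Q'\cap M'^+$. The first set contains $M^\sigma\cap M^+$, and likewise the second contains $M'^{\sigma'}\cap M'^+$. So $Z\cap M^+$ corresponds to a dense open subset of a component $Z'$ of $M'^{\sigma'}$, and $\O(Z)=\O(Z')_{\geq0}$. If $\O(Z')$ had nonzero elements of negative degree, then $\O(Z')_0$ would have dimension $d-1$ and $Z$ would split. Thus $Z'=Z$.

Condition (M1) for $(G',V')$ follows from the isogeny. The closed orbits of $G$ and $G'$ above a point of $Z\cap M^+$ lie above the same $G''$-orbit in $Y$, so they have isomorphic isotropy groups. Finally $nk-n^2=n'k-n'^2$, so $\dim V-\dim G$ is unchanged. This gives (M2).
\end{proof}

\section{Large simple factors}\label{sec:large}
For a reductive group $K$, a $K$-module $U$ and $y\in U\oplus U^*$, put
$$
s(K,U,y)=\dim U-\dim Ky.
$$
If the value of the moment map at $y$ is fixed by $K$, then the orbit $Ky$ is isotropic. In that case $s\geq0$, and $2s$ is the dimension of $(\liek y)^\perp/\liek y$. This section and the next are devoted to the following result.

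\begin{theorem}\label{thm:bound}
Given $d$, there is a number $c(d)$ with the following property. Suppose that $V$ is reduced, that $e\leq d$, and that there is a point $x\in E$ such that
\begin{enumerate}
\item[(a)] $Gx$ is closed and the moment map of $G\times T$ vanishes at $x$;
\item[(b)] the identity component of $(G\times T)_x$ is a torus contained in $G$;
\item[(c)] $s(G,V,x)\leq d$.
\end{enumerate}
Then $\dim V\leq c(d)$.
\end{theorem}

We first need a substitute for reducedness at certain other simple factors.

\begin{lemma}\label{lem:vectors}
Let $n=\dim F$ and $k\leq n-5$. Suppose that $K$ is $\SO(F)$ or $\Sp(F)$ and $U=kF$, or that $K=\GL(F)$ and $U$ is $\wedge^2F\oplus kF$ or $S^2F\oplus kF$. Then every zero of the moment map in $U\oplus U^*$ is annihilated by a nonzero nilpotent element of $\liek$.
\end{lemma}

\begin{proof}
In the first case the point is a linear map $F^*\to\C^{2k}$, and the moment equation says that the image is isotropic for a nondegenerate form. So its $2k$ vectors span a subspace of $F$ of dimension at most $k$. The orthogonal complement contains a totally isotropic plane $P$. A nonzero element of $\wedge^2P$ (resp.\ $S^2P$) does what we want.

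In the second case the point consists of $a\colon F^*\to F$, $b\colon F\to F^*$, $A\colon\C^k\to F$ and $B\colon F\to\C^k$, where $a^*=\eta a$ and $b^*=\eta b$ for a sign $\eta$. After rescaling $b$, the moment equation and its transpose are
$$
ab+AB=0,\qquad ba+B^*A^*=0.
$$
Hence $B^*A^*b=bAB$, so $A^*b$ maps $\ker B$ to $\ker B^*$. It follows that $D=\ker B\cap\ker A^*b$ has dimension at least $n-k\geq5$. The same holds for $D'=\ker A^*\cap\ker Ba$.

If $D\cap\ker b$ and $D'\cap\ker a$ both have dimension at least $2$, choose nonzero $u$ and $u'$ in them with $u'(u)=0$. Then $\xi=u\otimes u'$ is nilpotent and annihilates $a$, $b$, $A$ and $B$. Otherwise we may assume by symmetry that $b$ is injective on a four-dimensional subspace of $D$. This subspace contains a plane $P$ with $\langle bP,P\rangle=0$. Take $0\neq\beta\in P\otimes P$ with $\beta^*=-\eta\beta$, view it as a map $F^*\to F$, and put $\xi=\beta b$. Then $\xi\neq0$, $\xi^2=0$, $\xi A=0$, $B\xi=0$ and $b\xi+\xi^*b=0$. Finally,
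$$
\xi a+a\xi^*=\beta ba-ab\beta=-\beta B^*A^*+AB\beta=0.\qedhere
$$
\end{proof}

Suppose now that Theorem \ref{thm:bound} fails. Then there is a sequence of triples $(G,V,x)$ satisfying its hypotheses with $N=\sqrt{\dim V}\to\infty$. We pass to subsequences freely. The symbols $O$ and $o$ refer to this sequence.

\subsection{The shape of $V$}
Let $G_i$ be a simple factor. We have $s(G_i,V,x)\geq0$, so (b) gives $\dim G_i-\rank G_i\leq N^2$ and $\dim G_i=O(N^2)$. Each $U_j$ is a tensor product of $O(\log N)$ nontrivial modules of simple factors, and all but the two largest have dimension at most $N^{2/3}$. So all but at most $2d$ of the simple factors have total dimension $O(N^{4/3}\log N)$. On the other hand, $\dim G\geq N^2-d$ by (c).

We may therefore assume that there is a fixed nonempty finite set of \emph{large\/} factors $G_i$, for which $\dim G_i/N^2$ has a positive limit, and that the other factors have total dimension $o(N^2)$. A large factor is a classical group. Let $F_i$ be its natural module and $n_i=\dim F_i$, so that $n_i/N\to\nu_i>0$. Let $K_i$ be $\GL(F_i)$ if $G_i=\SL(F_i)$, and let it be $\SO(F_i)$ or $\Sp(F_i)$ in the other cases.

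Let $G_*$ be the product of the large factors, and let $V_*$ be the sum of the nontrivial $G_*$-submodules of $V$. By Weyl's dimension formula, an irreducible $G_i$-module which does not occur in a tensor product of at most two copies of $F_i$ or $F_i^*$ has dimension at least a constant times $n_i^3$. So $V_*$ is a sum of $G_*$-modules of the following kinds, where each $F_i$ may be replaced by its dual.
\begin{enumerate}
\item $F_i\otimes F_j$ with $i\neq j$.
\item $\wedge^2F_i$ or $S^2F_i$.
\item $\End(F_i)$, where $K_i=\GL(F_i)$.
\item $F_i$. We call these summands \emph{vectors\/} and denote their number by $w_i$.
\end{enumerate}
Here we have added a trivial summand to each traceless module in (2) and (3), and we give $x$ zero coordinates in the added summands. The number of summands of the first three kinds is bounded, so we may assume that their list is constant.

For $i\neq j$, let $a_{ij}=a_{ji}$ be the number of summands of kind (1) involving $i$ and $j$. Define $a_{ii}$ and $\varepsilon_i$ by adding the following contributions to the pair $(a_{ii},\varepsilon_i)$:
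\begin{itemize}
\item $(1,-1)$ for each summand $\wedge^2F_i$, and once more if $K_i$ is symplectic;
\item $(1,1)$ for each summand $S^2F_i$, and once more if $K_i$ is orthogonal;
\item $(2,0)$ for each summand $\End(F_i)$.
\end{itemize}
Put $K=\prod K_i$ and $k_i=\sum_ja_{ij}n_j+w_i$. Then $\dim V_*-\dim K$ equals
\begin{equation}\label{eq:chi}
\begin{aligned}
\chi(n)&=\tfrac12\sum_{i,j}a_{ij}n_in_j-\sum_in_i^2+\sum_i(w_i+\tfrac12\varepsilon_i)n_i\\
&=\tfrac12\sum_in_i(k_i-2n_i)+\tfrac12\sum_i(w_i+\varepsilon_i)n_i.
\end{aligned}
\end{equation}
The center of $\liek$ acts on each $U_j$ by a scalar. So it acts through $\Lie T$, and the moment map of $K$ vanishes at $x$. We have
\begin{equation}\label{eq:k}
k_i\geq2n_i-4\ \text{ for all }i,\qquad k_i\geq2n_i\ \text{ if }a_{ii}\neq1.
\end{equation}
Indeed, this is clear if $a_{ii}\geq2$, it is reducedness if $a_{ii}=0$, and it follows from (b) and Lemma \ref{lem:vectors} if $a_{ii}=1$.

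\subsection{The matrix $a$}
Let $G_J$ be the product of the factors which are not large but act nontrivially on $V_*$. Let $G_I$ be the product of the remaining factors which are not large, and let $V_I$ be the sum of the nontrivial $G_I$-submodules of $V$. We write $x$ also for its projections. Since $V_I\cap V_*=0$ and $s(G_I,V_I,x)\geq0$, condition (c) gives
\begin{equation}\label{eq:upper}
\chi(n)-O(1)\leq s(G_*,V_*,x)\leq\dim G_J+O(1).
\end{equation}
We know that $\dim G_J=o(N^2)$. Also $\dim G_J\leq\sum w_i^2+O(1)$, because $G_J$ acts with finite kernel on the multiplicity spaces of $V_*$. By \eqref{eq:chi} and \eqref{eq:k}, $\chi(n)\geq\frac12\sum w_in_i-O(N)$. The first bound on $\dim G_J$ now gives $w_i=o(N)$, and then the second gives $w_i=O(1)$. So we may take the $w_i$ constant, and \eqref{eq:upper} shows that
\begin{equation}\label{eq:bounded}
s(G_*,V_*,x)=O(1).
\end{equation}
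Using \eqref{eq:chi} and \eqref{eq:k} again, we find that $k_i-2n_i=O(1)$ for all $i$. Thus $(a-2)n=O(1)$ and $a\nu=2\nu$.

The number $s(G_*,V_*,x)$ is a sum of nonnegative terms, one for each connected component of the graph with adjacency matrix $a$. From now on we keep only one component, and $G_*$, $V_*$ and $K$ refer to it. By the Perron--Frobenius theorem, the kernel of $a-2$ is spanned by a primitive vector $\delta$ of positive integers. So $n=m\delta+O(1)$, where $m\to\infty$. For any vector $n'=m\delta+O(1)$, formula \eqref{eq:chi} gives
\begin{equation}\label{eq:kappa}
\chi(n')=m\kappa+O(1),\qquad\text{where }\kappa=\sum_i(w_i+\tfrac12\varepsilon_i)\delta_i.
\end{equation}
By \eqref{eq:upper} and \eqref{eq:bounded} we must have $\kappa\leq0$.

\section{The extended Dynkin case}\label{sec:affine}
Counting dimensions does not exclude $\kappa\leq0$. We will get a contradiction by turning $x$ into a semisimple module of a deformed preprojective algebra. Let $S=\C^*$ act on $V_*$ by scaling all the vectors. Like the center of $K$, it acts through $T$.

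\begin{lemma}\label{lem:rotate}
There is a point $y\in V_*\oplus V_*^*$ with the following properties.
\begin{enumerate}
\item The orbit $Ky$ is closed, and the value of the moment map at $y$ is fixed by $K$.
\item $K_y^0$ is a torus and $s(K,V_*,y)=O(1)$.
\item If $w\neq0$ and $\varepsilon\neq0$, then $(K\times S)_y^0\subset K$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a maximal compact subgroup $C$ of $K\times S$ and an invariant Hermitian metric on $V_*$. Then $V_*\oplus V_*^*$ is a quaternionic $C$-module. The real and complex moment maps together form a map to $(\Lie C)^*\otimes\operatorname{Im}\mathbb H$ which is equivariant for the unit quaternions \cite{HKLR}.

The complex moment map vanishes at $x$. The orbit $G_*x$ is closed, since $G_*$ is normal in $G$. By \cite{KempfNess} we may move $x$ in this orbit so that the real moment map vanishes on the derived algebra of $\Lie C$. Put $y=(1+\mathbf j)x/\sqrt2$. Then the real moment map vanishes at $y$, the complex one is central at $y$, and $C_y=C_x$. By \cite{KempfNess}, $Ky$ is closed and $(K\times S)_y$ is the complexification of $C_y$. So it is reductive and contained in $(K\times S)_x$. Now (1) is clear, and (2) follows from (b) and \eqref{eq:bounded}.

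For (3), let $(\xi+\zeta,c)\in\liek\oplus\Lie S$ annihilate $x$, where $\xi\in\lieg_*$ and $\zeta=(\zeta_i)$ is central. Then $(\zeta,c)$ acts as an element of $\Lie T$, which is zero by (b). If $\varepsilon_i\neq0$, then $K_i$ is semisimple or there is a summand of kind (2) at $i$, so $\zeta_i=0$. A summand of kind (1) gives $\zeta_i=\pm\zeta_j$. So $\zeta=0$ by connectedness, and $c=0$ since $w\neq0$.
\end{proof}

\subsection{Unfolding}
We realize $(K,V_*)$ as the fixed part of an involution of a quiver, as in \cite{DerksenWeyman}. If $K_i=\GL(F_i)$, take two vertices $i$ and $i^*$, with spaces $F_i$ and $F_{i^*}=F_i^*$. Otherwise take one vertex $i=i^*$, and identify $F_i$ with $F_i^*$ by the form. Add a vertex $\infty=\infty^*$ with $F_\infty=\C$. A summand of kind (1), (3) or (4) has the form $\Hom(F_u,F_v)$, and for it we draw two arrows $u\to v$ and $v^*\to u^*$. A summand of kind (2) lies in some $\Hom(F_{u^*},F_u)$, and for it we draw one arrow $u^*\to u$.

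Let $\widehat V$ be the space of representations of this quiver and let $\widehat K=\prod_{u\neq\infty}\GL(F_u)$. Transposition gives an anti-involution $\dagger$ of $\bigoplus_{u\neq\infty}\End(F_u)$, hence an involution $\tau(g)=(g^\dagger)\inv$ of $\widehat K$ with $(\widehat K^\tau)^0=K$. There is a compatible involution $\tau$ of $\widehat V$ with $\widehat V^\tau=V_*$. It interchanges the two arrows of each pair by transposition, and it is plus or minus transposition on each unpaired arrow.

Regard $y$ as a $\tau$-fixed point of $\widehat V\oplus\widehat V^*$. The value of the moment map of $\widehat K$ at $y$ is $\tau$-fixed and is central on $\liek$. So it is given by scalars $\lambda_u$ with $\lambda_{u^*}=-\lambda_u$. Thus $y$ is a module $X$ of the deformed preprojective algebra with parameter $\lambda$, for a suitable $\lambda_\infty$. By Luna's criterion \cite{LunaAdherences}, the orbit of a $\tau$-fixed point under $\widehat K$ is closed if its orbit under $\widehat K^\tau$ is closed. Hence $X$ is semisimple.

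Let $Q$ be the quiver obtained by deleting $\infty$. Put $\delta_{i^*}=\delta_i$. The equation $a\delta=2\delta$ says that $2\delta_u$ is the sum of the values of $\delta$ at the neighbors of $u$ in $Q$, counted with multiplicity. So the components of $Q$ are extended Dynkin quivers.

\begin{lemma}\label{lem:simple}
The simple summands of $X$ which vanish at $\infty$ have bounded dimension.
\end{lemma}

\begin{proof}
We claim that $\lambda\cdot\delta=0$ on each component of $Q$. If $Q$ is connected, this follows from $\lambda_{u^*}=-\lambda_u$. Otherwise all the $K_i$ are general linear groups and there are no summands of kind (2). Then $\varepsilon=0$, so $\kappa\leq0$ gives $w=0$. All $a_{ii}$ are even, so $(a-2)n\geq0$ by \eqref{eq:k}. Pairing with $\delta$ shows that equality holds, so $n$ is a multiple of $\delta$. Taking traces in the preprojective relations gives $\lambda\cdot n=0$ on each component, and the claim follows.

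We now use a theorem of Crawley-Boevey \cite[Theorem 1.2]{CB}. Let $p=1-q$, where $q$ is the Tits form. The dimension vector $\beta$ of a simple module is a positive root with $\lambda\cdot\beta=0$, and $p(\beta)>\sum p(\beta^t)$ whenever $\beta$ is a sum of two or more positive roots $\beta^t$ orthogonal to $\lambda$. Let $\delta'$ be the minimal positive imaginary root of the component supporting $\beta$. If $\beta\not\leq\delta'$, then $\beta-\delta'$ is a positive root orthogonal to $\lambda$, and $p(\beta)\leq1=p(\delta')$. This is impossible, so $\beta\leq\delta'$.
\end{proof}

For any dimension vector $n'$ which is even at the symplectic vertices, let $K(n')$ and $V(n')$ be defined in the same way as $K$ and $V_*$. Then $\dim V(n')-\dim K(n')=\chi(n')$. Let $V^\circ(n')$ be $V(n')$ with the vectors omitted.

\begin{lemma}\label{lem:core}
We have $w\neq0$ and $\kappa=0$, and there is an integer vector $n^0$ with $\chi(n^0)\geq1$.
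\end{lemma}

\begin{proof}
Write $X=X_\infty\oplus\bigoplus_jX_j^{m_j}$, where the summands are simple and distinct and $X_\infty$ is the one which is nonzero at $\infty$. The Lie algebra of $\widehat K_y$ is the associative algebra $\mathcal A=\bigoplus_j\End(\C^{m_j})$. It is stable under $\dagger$, and $\liek_y=\{\xi\in\mathcal A\mid\xi^\dagger=-\xi\}$ is abelian. So $m_j\leq2$ for all $j$.

Let $p_1,\dots,p_r$ be the minimal $\dagger$-fixed central idempotents of $\mathcal A$. Together with $1-\sum p_l$ they decompose each $F_i$, orthogonally if $F_i$ has a form. Let $n^1,\dots,n^r$ and $n^0$ be the corresponding dimension vectors. The involutions $1-2p_l\in\widehat K^\tau$ fix $y$. Therefore $y=y_0+\dots+y_r$, where $y_0\in V(n^0)\oplus V(n^0)^*$ and $y_l\in V^\circ(n^l)\oplus V^\circ(n^l)^*$ for $l\geq1$. Each $y_l$ has central moment value, given by $\lambda$.

The point $y_0$ unfolds to $X_\infty$. For $l\geq1$, the point $y_l$ unfolds to a sum of at most two of the $X_j$, so $n^l$ is bounded by Lemma \ref{lem:simple}. Different $y_l$ unfold to nonisomorphic modules. So those with the same dimension vector lie in different orbits.

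Let $s_l$ be the number $s$ attached to $y_l$. The part of $(\liek y)^\perp/\liek y$ fixed by all the $1-2p_l$ is the direct sum of the corresponding spaces for the $y_l$. Hence $\sum s_l\leq s(K,V_*,y)=O(1)$, and only boundedly many $s_l$ are positive. If $s_l=0$, then the tangent space at $y_l$ to the fiber of the moment map equals the tangent space to the orbit. So the orbit is open in that fiber. The fibers of a fixed morphism have a bounded number of irreducible components, and only finitely many moment maps occur for $l\geq1$. We conclude that $r=O(1)$, and so $n^0=m\delta+O(1)$.

In particular $n^0\neq0$, which forces $w\neq0$ because $X_\infty$ is simple. Simplicity also shows that $y_0$ has finite isotropy group in $K(n^0)$. So $\chi(n^0)=s_0\geq0$. By \eqref{eq:kappa} we get $\kappa=0$, and hence $\varepsilon\neq0$. By Lemma \ref{lem:rotate}(3), the isotropy group of $y_0$ in $K(n^0)\times S$ is still finite. The orbit of $y_0$ under this group is isotropic, so $\chi(n^0)-1\geq0$.
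\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bound}]
We show that Lemma \ref{lem:core} is contradictory. It gives $\sum\varepsilon_i\delta_i=-2\sum w_i\delta_i<0$. Since $|\varepsilon_i|\leq a_{ii}$, the matrix $a$ has nonzero diagonal. Take two copies of the graph of $a$ without its loops, and join the two copies of each vertex $i$ by $a_{ii}$ edges. The result is an extended Dynkin graph with an involution which fixes no vertex. So it is of type $\widetilde{\mathsf A}$ or $\widetilde{\mathsf D}$, and we have two cases.

In the first case the graph of $a$ is a path $1,\dots,r$ with $a_{11}=a_{rr}=1$, or with $a_{11}=2$ if $r=1$, and $\delta=(1,\dots,1)$. Then $\varepsilon_i=-a_{ii}$ for all $i$, and there is exactly one vector, say at the vertex $j$. For any integer vector $n$, put $c_i=n_{i+1}-n_i$. By \eqref{eq:chi},
$$
\chi(n)=-\tfrac12\sum_{i<j}(c_i^2-c_i)-\tfrac12\sum_{i\geq j}(c_i^2+c_i)\leq0.
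$$

In the second case the graph is a path $1,\dots,r$ with $a_{rr}=1$, together with two further vertices $+$ and $-$ joined to the vertex $1$. Here $\delta$ is $2$ on the path and $\delta_\pm=1$. Then $\varepsilon_r=-1$, and there is exactly one vector, say at the vertex $+$. With $c_i$ as before and $u_\pm=n_\pm-n_1/2$ we get
$$
\chi(n)=u_+-u_+^2-u_-^2-\tfrac12\sum_i(c_i^2+c_i)\leq\tfrac14.
$$
In neither case can we have $\chi(n^0)\geq1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:admissible} it is enough to show that there are finitely many admissible varieties $Z$ of dimension $d$. We use induction on $d$. By Lemma \ref{lem:split} we may assume that $Z$ does not split. Take a model with $V$ reduced (Proposition \ref{prop:castling}) and a point $x$ as in (M2).

The components of the moment map of $T$ are $G$-invariants of nonzero weight for $\sigma$, so they vanish at $x$. By (M1), $e\leq d$ and the image of $x$ in $Z$ has finite isotropy group in $T$. With (M2), this gives all the hypotheses of Theorem \ref{thm:bound}. So $\dim V\leq c(d)$, which leaves finitely many pairs $(G,V)$. For each pair choose finitely many $T^+$-homogeneous generators of $\O(M)$. The set $M^\sigma$ depends only on which of their weights vanish on $\sigma$. So there are finitely many sets $M^\sigma$, each with finitely many components.
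\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:bounds}]
Write each of the finitely many varieties $Z$ as a closed subscheme of some $\C^g$ defined by $r$ equations. For any positive grading of $\O(Z)$, the minimal numbers of generators and relations can be computed in the completed local ring at the vertex. So they are at most $g$ and $r$. By the Hilbert syzygy theorem, the homological dimension is at most $g$.

If derivations lift, then their values at $z\in Z$ span exactly the tangent space of the stratum through $z$ \cite[Proposition 2.2]{SchVector}. The strata are then the irreducible components of the sets where this span has constant dimension, and so they depend only on $Z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:large}]
Pass to the simply connected cover of $G$. We check the hypotheses of Theorem \ref{thm:bound} for $x=(v,0)$ with $v\in V_\pr$ general. Conditions (a) and (c) are clear.

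Suppose that $t\in\Lie T$ acts trivially on $Z$. For $v'\in V_\pr$ we have $tv'=\xi(v')v'$ for a unique $\xi(v')\in\lieg$. The map $\xi$ is regular, equivariant and homogeneous of degree zero. It extends to $V$ since $V\setminus V_\pr$ has codimension at least two. So $\xi$ is a $G$-invariant constant, and $t=0$. Thus $T$ acts on $Z$ with finite kernel, which gives (b) and $e\leq d$.

Since $V$ is $2$-large, the set of pairs $(v',\xi)$ with $0\neq\xi\in\lieg_{v'}$ has dimension at most $\dim V-2$. Let $\SL(F)$ be a factor acting through $k$ copies of $F$ or $F^*$, and let $n=\dim F$. The pairs in which $\xi$ is a nilpotent endomorphism of $F$ of rank one form a set of dimension $\dim V-k+2n-2$. So $k\geq2n$ and $V$ is reduced. Hence $\dim V\leq c(d)$, and there are finitely many pairs $(G,V)$.
\end{proof}

\end{document}
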